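\documentclass[letterpaper]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage[hidelinks]{hyperref}

\newcommand{\KK}{\mathbb{K}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\BP}[1]{\mathrm{BP}\langle #1\rangle}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cR}{\mathscr{R}}
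\newcommand{\cS}{\mathscr{S}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cY}{\mathscr{Y}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\title{On the failure of redshift in the algebraic $K$-theory of ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
For every prime $p$ and every $n\geq 1$, we construct a ring spectrum which is additively a finite sum of shifts of the connective Morava $K$-theory $k(n)$ and whose $p$-local algebraic $K$-theory is concentrated in degree zero. Rognes' chromatic redshift problem therefore has a negative answer at every positive height: $K$-theory can lower the height from $n$ to $0$. The construction also yields a nonzero finite algebra over Morava $E$-theory on which every additive invariant vanishes.

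\paragraph{Mathematics Subject Classification 2020.} Primary: 19D55, 55P43. Secondary: 14F08, 18N60, 19D35, 55N22.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the effect of algebraic $K$-theory on the chromatic height of an $\EE_1$-ring which is as finite as its height allows. Fix a prime $p$. Following Mahowald and Rezk~\cite{mr}, a bounded below $p$-complete spectrum $M$ has \emph{fp-type $n$} if the total homotopy of $F\otimes M$ is finite for finite spectra $F$ of type $n+1$ and infinite for those of type $n$. It has \emph{pure fp-type $n$} if moreover $\pi_*(F\otimes M)$ is finitely generated and free over the polynomial ring on a $v_n$-self map, for some $F$ of type $n$. The basic examples are $\BP{n}_p$ and the connective Morava $K$-theory $k(n)$, with
\[
\pi_*\BP{n}_p\cong\ZZ_p[v_1,\ldots,v_n]\qquad\text{and}\qquad\pi_*k(n)\cong\FF_p[v_n].
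\]

Rognes introduced redshift in the following form~\cite{rognes}, under the name \emph{chromatic red-shift problem}. Later variants appear in~\cite{ar02,ar08}.

\begin{question}[Rognes]\label{q:rognes}
Let $R$ be an $\EE_1$-ring of pure fp-type $n$. Does $\TC(R)$ have pure fp-type $n+1$?
\end{question}

The question makes two predictions. One is that $\TC(R)$ is again finite in the above sense, and this can only be expected when $R$ is regular in some way. The other is that the height goes up by exactly one. The second prediction is the one that gave the phenomenon its name, and a great deal is now known in its favor. Ausoni and Rognes verified it for $\BP{1}$ and $k(1)$ at $p\geq 5$~\cite{ar02,ar12}. Hahn and Wilson proved it for $\EE_3$-forms of $\BP{n}$~\cite{hw}, and there are analogous theorems for $\EE_1$-$\mathrm{MU}$-algebra forms of $k(n)$ and $\BP{n}$~\cite{akhw,ak}. The height never goes up by more than one~\cite{lmmt,cmnn24}, and for $\EE_\infty$-rings of nonnegative height it always does go up~\cite{yuan,bsy}.

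Some hypothesis is certainly needed, since the endomorphism ring of an infinite free module has no $K$-theory. Ramzi~\cite{ramzi} has shown that redshift also fails for certain very large rigid symmetric monoidal $\infty$-categories. Examples of this kind are far from finite, and so they say nothing about Question~\ref{q:rognes}. To our knowledge, no ring of fp-type $n$ was known whose $K$-theory fails to reach height $n+1$.

We show that the height can drop all the way to zero, at every prime and every positive height.

\begin{theorem}\label{thm:main}
For every prime $p$ and every $n\geq 1$ there is an $\EE_1$-ring $R$ with the following properties.
\begin{enumerate}
\item The underlying spectrum of $R$ is a nonzero finite sum of shifts of $k(n)$. In particular, $R$ has pure fp-type $n$.
\item $\KK_i(R)\otimes\ZZ_{(p)}=0$ for all $i\neq 0$.
\item $\TC(R)$ has fp-type $0$.
\end{enumerate}
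\end{theorem}

Thus the finiteness predicted by Rognes holds for $R$, and it is the shift in height that fails. The ring $R$ is $(-1)$-connective. Redshift fails for its connective cover as well.

\begin{corollary}\label{cor:connective}
The ring $\tau_{\geq 0}R$ has pure fp-type $n$, and both $\KK(\tau_{\geq 0}R)$ and $\TC(\tau_{\geq 0}R)$ are $T(m)$-acyclic for every $m\geq 1$.
\end{corollary}

Our approach is through localization sequences. Blumberg and Mandell~\cite{bm} established a fiber sequence
\[
\KK(\ZZ)\rightarrow\KK(\mathrm{ku})\rightarrow\KK(\mathrm{KU})
\]
whose first map is a transfer. Antieau, Barthel, and Gepner~\cite{abg} described the fiber of a general localization of this kind and showed that the analogous sequence for $\BP{n}$ is not a fiber sequence when $n>1$. In the sequence for $\mathrm{ku}$, the height $2$ information is carried by the periodic term. We first construct a periodic ring which carries no information at all.

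\begin{theorem}\label{thm:phantom}
For every $p$ and every $n\geq 1$ there are a height $n$ Morava $E$-theory $E$ with finite residue field and an $\EE_1$-$E$-algebra $A$ such that
\begin{enumerate}
\item as an $E$-module, $A$ is perfect and has $E$ as a summand, and
\item $F(A\otimes_EB)\simeq 0$ for every $\EE_1$-$E$-algebra $B$ and every additive invariant $F$.
\end{enumerate}
In particular $\KK(A)\simeq\mathrm{THH}(A)\simeq 0$.
\end{theorem}

We then show that a ring of this kind, taken modulo the maximal ideal of $\pi_0E$, has a bounded below model for which d\'evissage does hold.

\begin{theorem}\label{thm:sequence}
The ring $R$ of Theorem~\ref{thm:main} has an element $u\in\pi_2R$ for which there is a fiber sequence
\[
\KK(X_\kappa)^{\oplus(\ell-1)}\rightarrow\KK(R)\rightarrow\KK(R[u^{-1}]).
\]
Here $X_\kappa$ is an elliptic curve over a finite field $\kappa$ of characteristic $p$, and $\ell\neq p$ is a prime. The spectrum $\KK(R[u^{-1}])$ is annihilated by a power of $\ell$.
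\end{theorem}

The idea of the construction is as follows. Let $G=\ZZ/\ell$. We use two $E$-linear categories with $G$-action.

The first is the category of perfect complexes on an elliptic curve, with $G$ acting by translation. This action is free, and yet it is trivial on $K$-theory after inverting $\ell$. The second is the category of $E$-modules with a filtration of length $\ell-1$, with $G$ acting by rotation. The $\ell$th power of the rotation is $\Sigma^2$, so this action exists only because $E$ is periodic. It has no invariants on $K$-theory after inverting $\ell$.

Now take the $G$-equivariant objects in the tensor product of the two categories. Freeness of the first action implies that, away from $\ell$, the $K$-theory of this category consists of the $G$-invariants in the $K$-theory of the tensor product. There are none.

Several ingredients have precedents. Pairing a translation with an action on a second factor is the classical construction of bielliptic surfaces. Proper categories with torsion or vanishing $K$-theory are known in algebraic geometry as quasi-phantoms and phantoms, and they have been found as semiorthogonal components of special varieties~\cite{bgs,go,krah}. We do not use those examples, but the device of tensoring two of them with coprime torsion is due to Gorchinskiy and Orlov~\cite{go}. The rotation is the paracyclic structure on Waldhausen's $S_\bullet$-construction~\cite{dk,gs,rotation}. The bounded below model is a spectral version of the Auslander algebra~\cite{auslander}.

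\begin{remark}
Our rings are only associative, and the theorem leaves redshift for commutative rings untouched. The d\'evissage used in the proof also gives a quick answer to the open question at the end of~\cite{abg}: the negative $K$-groups of $E(n)$ vanish. See Corollary~\ref{cor:negative}.
\end{remark}

\paragraph{Outline.}
Section~\ref{sec:ktheory} collects what we need about additive invariants and localization. Sections~\ref{sec:curve} and~\ref{sec:rotation} construct the two group actions. We prove Theorem~\ref{thm:phantom} in Section~\ref{sec:phantom} and Theorem~\ref{thm:sequence} in Section~\ref{sec:model}. Section~\ref{sec:rognes} contains the proof of Theorem~\ref{thm:main} and some comments on its scope.

\paragraph{Notation.}
Categories are $\infty$-categories and modules are right modules. We write $\Perf(B)$ for the compact $B$-modules, $\Map$ for mapping spectra, $\KK$ for nonconnective algebraic $K$-theory, and $\TC$ for $p$-complete topological cyclic homology. If $k$ is an $\EE_\infty$-ring, a $k$-linear category is a $\Perf(k)$-module in small idempotent complete stable categories. Additive and localizing invariants are as in~\cite{bgt}, except that they need not preserve filtered colimits. The telescope of a $v_m$-self map is $T(m)$, and $T(0)=\mathbb{S}[1/p]$.

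\section{Additive invariants and localization}\label{sec:ktheory}

\subsection{Classes of functors}

Let $k$ be an $\EE_\infty$-ring. A $k$-linear functor $\Phi\colon\cA\rightarrow\cB$ has a class $[\Phi]\in\KK_0(\Fun_k(\cA,\cB))$. Composition and tensor product of functors induce bilinear pairings of these groups. An additive invariant $F$ takes a cofiber sequence of functors $\Phi'\rightarrow\Phi\rightarrow\Phi''$ to a relation $F(\Phi)\simeq F(\Phi')+F(\Phi'')$. Hence the homotopy class of $F(\Phi)$ depends only on $[\Phi]$, and does so additively.

\begin{definition}
A $k$-linear category $\cA$ is \emph{annihilated by} the integer $N$ if $N[\id_\cA]=0$.
\end{definition}

The next lemma is immediate from the remarks above.

\begin{lemma}\label{lem:annihilated}
If $\cA$ is annihilated by $N$, then so is $\cA\otimes_k\cB$ for every $k$-linear $\cB$, and multiplication by $N$ is null on $F(\cA)$ for every additive invariant $F$.
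\end{lemma}

Let $G$ be a finite group whose order is invertible in $\pi_0k$, and let $\cD$ be a $k$-linear category with $k$-linear $G$-action. The forgetful functor $\res\colon\cD^{hG}\rightarrow\cD$ has a two-sided adjoint $\ind$, with
\[
\res\circ\ind\simeq\bigoplus_{g\in G}g\qquad\text{and}\qquad\ind\circ g\simeq\ind.
\]
The norm functor $\cD_{hG}\rightarrow\cD^{hG}$ is fully faithful, and its image is the thick subcategory generated by the induced objects; see~\cite[Section~2]{cmnn24}. By averaging, every object $M$ of $\cD^{hG}$ is a retract of $\ind(\res M)$. So the norm functor is an equivalence, and we write $\cD_G$ for both categories. Its formation commutes with tensoring by a category with trivial action. If $D$ generates $\cD$, then $\ind(D)$ generates $\cD_G$. If $G$ acts on a $k$-algebra $B$, then $\Perf(B)_G\simeq\Perf(B\rtimes G)$, where $B\rtimes G$ is the twisted group ring.

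\subsection{Localization sequences}

We will use Zariski descent in the following form~\cite[Appendix~A]{cmnn20}. Let $Z$ be a quasi-compact quasi-separated spectral scheme and let $\cM$ be a $\Perf(Z)$-module. For a quasi-compact open $U\subseteq Z$, put $\cM(U)=\cM\otimes_{\Perf(Z)}\Perf(U)$. If $Z=U_0\cup U_1$ and $F$ is a localizing invariant, then
\begin{equation}\label{eq:mv}
F(\cM)\simeq F(\cM(U_0))\times_{F(\cM(U_0\cap U_1))}F(\cM(U_1)).
\end{equation}

The following d\'evissage statement is essentially that of Barwick and Lawson~\cite{bl}.

\begin{proposition}\label{prop:devissage}
Let $B$ be a connective $\EE_1$-ring such that $\pi_0B$ is right noetherian and each $\pi_iB$ is a finitely generated $\pi_0B$-module. Let $u\in\pi_2B$ be an element whose powers satisfy the right Ore condition and such that $B/u$ is bounded above. Let $\overline B$ be a quotient of $\pi_0B$ by a nilpotent ideal. Suppose that $\overline B$ has finite right global dimension and is perfect as a $B$-module. Then restriction and extension of scalars give a fiber sequence
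\[
\KK(\overline B)\rightarrow\KK(B)\rightarrow\KK(B[u^{-1}]).
\]
\end{proposition}

\begin{proof}
By~\cite[Theorem~1.3]{abg} and its proof, the fiber of the second map is the $K$-theory of the kernel of $\Perf(B)\rightarrow\Perf(B[u^{-1}])$, and this kernel is the thick subcategory generated by $B/u$.

Let $\cN$ be the category of $B$-modules $M$ such that $\bigoplus_i\pi_iM$ is finitely generated over $\pi_0B$. Each such $M$ has a finite filtration by shifts of finitely generated $\overline B$-modules, so it is perfect. Being bounded above, it lies in the kernel. Since $\cN$ is thick and contains $B/u$, it is equal to the kernel.

The Postnikov $t$-structure on $\cN$ is bounded, and its heart is the noetherian abelian category of finitely generated $\pi_0B$-modules. The functor $\Perf(\overline B)\rightarrow\cN$ is $t$-exact. It is an equivalence on connective $K$-theory by the theorem of the heart~\cite{barwick} and Quillen's d\'evissage theorem~\cite{quillen}. The negative $K$-groups of both sides vanish by~\cite{agh}.
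\end{proof}

The hypotheses can often be arranged by enlarging the generator of a periodic category before passing to the connective cover. We will do this in Section~\ref{sec:model}. Here is a simpler instance, which is not needed later.

\begin{corollary}\label{cor:negative}
For $n\geq 1$ and any $\EE_1$-ring structure on the Johnson--Wilson spectrum $E(n)$ inducing the usual product on homotopy groups, $\KK_i(E(n))=0$ for all $i<0$.
\end{corollary}

\begin{proof}
Let $\Gamma$ be the endomorphism ring of the generator $P=\bigoplus_{i=0}^{p^n-2}\Sigma^{2i}E(n)$. The odd homotopy groups of $\Gamma$ vanish, and an equivalence $\Sigma^2P\simeq P$ gives a unit $u\in\pi_2\Gamma$. Since $\pi_*P$ is a finitely generated projective generator of the category of evenly graded $\pi_*E(n)$-modules, $\pi_0\Gamma$ is right noetherian of finite global dimension.

Let $B=\tau_{\geq 0}\Gamma$. Its homotopy ring is a skew polynomial ring on $u$ over $\pi_0\Gamma$, so $B/u\simeq\pi_0\Gamma$ and $B[u^{-1}]\simeq\Gamma$. Proposition~\ref{prop:devissage} gives a fiber sequence
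\[
\KK(\pi_0\Gamma)\rightarrow\KK(B)\rightarrow\KK(E(n)).
\]
The first term is connective by regularity, and so is the second by~\cite[Theorem~9.53]{bgt}.
\end{proof}

\section{Translation on a spectral elliptic curve}\label{sec:curve}

We fix the following data for the rest of the paper. Let $\ell$ and $\ell'$ be distinct primes not dividing $p(p-1)$. Let $Y_\kappa$ be an ordinary elliptic curve over a finite field $\kappa$ of characteristic $p$, where $\kappa$ is so large that all $\ell\ell'$-torsion points are rational. Let $E$ be the Morava $E$-theory of the height $n$ Honda formal group over $\kappa$, and let $e=\tau_{\geq 0}E$. With $W=W(\kappa)$,
\[
\pi_*e\cong W[[u_1,\ldots,u_{n-1}]][u],\qquad |u|=2.
\]
We write $G=\ZZ/\ell$. Every construction made for $\ell$ can be repeated for $\ell'$.

Let $Y$ be the Serre--Tate canonical lift of $Y_\kappa$ to $W$; see~\cite{katz}. It is an elliptic curve whose $p$-divisible group has the form $H\times H^\vee$ with $H$ \'etale.

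\begin{proposition}\label{prop:lift}
There is a flat spectral scheme $\cY$ over $e$, equipped with a section, whose base change to $\pi_0e$ is $Y\times_W\mathrm{Spec}\,\pi_0e$ with its zero section.
\end{proposition}

\begin{proof}
We use two theorems of Lurie about strict elliptic curves over connective $\EE_\infty$-rings. These curves are by definition flat and come with a section. First, they are classified by a spectral Deligne--Mumford stack~\cite[Theorem~2.4.1]{ell}. So a compatible system of curves over the truncations $\tau_{\leq j}e$ determines a curve over $e$. Second, they satisfy the Serre--Tate theorem~\cite[Theorem~7.0.1]{ell}: if $B'\rightarrow B$ is a square-zero extension of connective $\EE_\infty$-rings by a connective $p$-complete module, then lifting a strict elliptic curve from $B$ to $B'$ is equivalent to lifting its $p$-divisible group.

The \'etale $p$-divisible group $H$ extends uniquely from $\pi_0e$ to $e$. The product of this extension with its Cartier dual is an extension of $H\times H^\vee$. We can therefore lift the curve up the Postnikov tower of $e$ one stage at a time.
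\end{proof}

The group scheme $Y[\ell]$ is constant. Let $X$ be the quotient of $Y$ by a subgroup of order $\ell$, and let $X_\kappa$ be its special fiber. The dual isogeny $X\rightarrow Y$ is a $G$-torsor, where $G$ acts on $X$ by translation. Being \'etale, it lifts uniquely to a $G$-torsor
\[
f\colon\cX\rightarrow\cY.
\]
The complements in $Y$ of the zero section and of a nonzero $\ell$-torsion section are affine, and they cover $Y$. They determine affine opens $U_0$ and $U_1$ which cover $\cY$ and have affine intersection. Their preimages give a cover of $\cX$ of the same kind. Products of spectral schemes will be taken over $e$.

\begin{lemma}\label{lem:generator}
\begin{enumerate}
\item The structure sheaf of the graph of any element of $G$ is perfect on $\cX\times\cX$. Pushforward along $\cX\rightarrow\mathrm{Spec}\,e$ and along either projection $\cX\times\cX\rightarrow\cX$ preserves perfect complexes.
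\item There is a vector bundle $V$ on $\cX$, pulled back from $\cY$, which generates $\Perf(\cX)$. The $e$-module $\End(V)$ is the fiber of a map of finite free modules and has $e$ as a summand.
\end{enumerate}
\end{lemma}

\begin{proof}
A bounded below module over a connective $\EE_\infty$-ring $B$ is perfect, with Tor-amplitude in a given interval, if this is true of its base change to $\pi_0B$; see~\cite[Section~2.7]{sag}. For flat $e$-algebras this base change is $-\otimes_e\pi_0e$. Assertion (1) therefore reduces to the corresponding facts about a classical smooth proper curve.

By the same criterion, the structure sheaf $\cO_0$ of the section of $\cY$ is perfect, and the fiber $I$ of $\cO_\cY\rightarrow\cO_0$ is a line bundle. Let $M$ be a quasi-coherent sheaf on $\cY$ with $\Map(\cO_\cY\oplus I,M)\simeq 0$. Then $\Map(\cO_0,M)\simeq 0$. As the section is affine, this means that its local equations act invertibly on $M$, so $M$ is pushed forward from $U_0$. Now $M(U_0)\simeq\Map(\cO_\cY,M)\simeq 0$, and hence $M\simeq 0$. Thus $\cO_\cY\oplus I$ is a generator. Since $f$ is affine, $V=f^*(\cO_\cY\oplus I)$ is a generator too.

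The module $\End(V)$ has Tor-amplitude in $[-1,0]$ and $\pi_0e$ is local, so $\End(V)$ is the fiber of a map of finite free modules. Its summand $\End(\cO_\cX)$ has base change $\pi_0e\oplus\Sigma^{-1}\pi_0e$. This summand therefore has two cells, and the attaching map, which is an element of $\pi_0e$, is zero.
\end{proof}

Identities in $\KK_0$ can also be checked classically.

\begin{lemma}\label{lem:injective}
If $Z$ is $\cY$ or $\cX\times\cX$, then $\KK_0(Z)\rightarrow\KK_0(Z\times_e\mathrm{Spec}\,\pi_0e)$ is injective.
\end{lemma}

\begin{proof}
Let $B$ be a flat $e$-algebra. Since $\pi_1B=0$, the fiber of $B\rightarrow\pi_0B$ is $2$-connective. By Waldhausen's connectivity estimate~\cite[Lemma~2.4]{lt} and~\cite[Theorem~9.53]{bgt}, the fiber of $\KK(B)\rightarrow\KK(\pi_0B)$ is $3$-connective. We compute the relative $K$-theory of $Z$ from that of affine schemes by applying~\eqref{eq:mv} once for each curve factor. Each application lowers the connectivity by at most one, so the relative $K$-theory of $Z$ is $1$-connective.
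\end{proof}

We can now record the two properties of the translation action that we need. Let $\sigma$ be the automorphism of $\Perf(\cX)$ given by the generator of $G$.

\begin{proposition}\label{prop:translation}
\begin{enumerate}
\item We have $\ell[\sigma]=\ell[\id]$ in $\KK_0(\Fun_e(\Perf(\cX),\Perf(\cX)))$.
\item The class $[f_*\cO_\cX]-\ell$ is nilpotent in $\KK_0(\cY)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $t$ be a section of $X$ of order $\ell$. In $X\times_WX$, let $\Delta$ be the diagonal and let $\Gamma$ be the graph of translation by $t$. Put $\delta=[\cO_\Gamma]-[\cO_\Delta]$. By Lemma~\ref{lem:generator}, perfect complexes on $\cX\times\cX$ define $e$-linear endofunctors of $\Perf(\cX)$, and graphs define the action of $G$. By Lemma~\ref{lem:injective} and base change from $W$, it is therefore enough for (1) to prove that $\ell\delta=0$ in $\KK_0(X\times_WX)$.

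Let $s(x,y)=y-x$, so that $\Delta=s^{-1}(0)$ and $\Gamma=s^{-1}(t)$. Let $M$ be the degree zero line bundle $\cO_X((0)-(t))$. Then $\cO(-\Gamma)\cong\cO(-\Delta)\otimes s^*M$. By the theorem of the square, $s^*M\cong M^{-1}\boxtimes M$, and this is trivial on $\Delta$. Hence
\[
\delta=[\cO(-\Delta)]-[\cO(-\Gamma)]=(1-[\cO_\Delta])(1-[s^*M])=[\cO\boxtimes\cO]-[M^{-1}\boxtimes M].
\]
The convolution of $L_1\boxtimes L_2$ with $L_3\boxtimes L_4$ has class $\chi(L_2\otimes L_3)[L_1\boxtimes L_4]$. Degree zero line bundles on a curve of genus one have Euler characteristic zero, so $\delta^2=0$ in the convolution ring. The unit of that ring is $[\cO_\Delta]$, and $[\cO_\Gamma]^\ell=[\cO_\Delta]$. Expanding $([\cO_\Delta]+\delta)^\ell$ gives $\ell\delta=0$.

For (2), the image of the class under the injection of Lemma~\ref{lem:injective} comes from a class of rank zero in $\KK_0(Y)$. Such a class is nilpotent, because $Y$ is a projective $W$-scheme of finite dimension.
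\end{proof}

\section{Rotation of filtered modules}\label{sec:rotation}

Let $[\ell-2]$ be the linearly ordered set with $\ell-1$ elements, and let $\cS=\Fun([\ell-2],\Sp^\omega)$.

\begin{lemma}\label{lem:rotation}
There is an automorphism $\rho$ of $\cS$ such that $\rho^\ell\simeq\Sigma^2$ and
\[
[\id]+[\rho]+\cdots+[\rho^{\ell-1}]=0\quad\text{in }\KK_0(\Fun^{\mathrm{ex}}(\cS,\cS)).
\]
\end{lemma}

\begin{proof}
Consider diagrams $M$ of finite spectra indexed by the poset of pairs $(i,j)\in\ZZ^2$ with $i\leq j\leq i+\ell$. Require that $M(i,i)\simeq M(i,i+\ell)\simeq 0$ and that every rectangle is bicartesian. Restriction to $M(0,1)\rightarrow\cdots\rightarrow M(0,\ell-1)$ identifies the category of such diagrams with $\cS$, the inverse being given by iterated fibers and cofibers~\cite{gs,rotation}. Define $(\rho M)(i,j)=M(i+1,j+1)$.

The rectangle with corners $(i,j)$, $(i,i+\ell)$, $(j,j)$, and $(j,i+\ell)$ depends functorially on $(i,j)$. It gives a natural equivalence $M(j,i+\ell)\simeq\Sigma M(i,j)$. Applying this twice gives $\rho^\ell\simeq\Sigma^2$.

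The Euler characteristics of the spectra $M(i,i+1)$, for $0\leq i<\ell$, define $\ell$ linear forms on $\KK_0(\cS)\cong\ZZ^{\ell-1}$. They are jointly injective, $\rho$ permutes them cyclically, and their sum is $\chi(M(0,\ell))=0$. So $1+\rho+\cdots+\rho^{\ell-1}$ acts by zero on $\KK_0(\cS)$. Finally, $\Fun^{\mathrm{ex}}(\cS,\cS)\simeq\Fun([\ell-2]^{\mathrm{op}}\times[\ell-2],\Sp^\omega)$. The Euler characteristics of the entries identify $\KK_0$ of this category with $\End(\KK_0(\cS))$.
\end{proof}

Let $\cC=\cS\otimes\Perf(E)\simeq\Fun([\ell-2],\Perf(E))$. We also write $\rho$ for the induced automorphism of $\cC$.

\begin{proposition}\label{prop:action}
There is an $E$-linear action of $G$ on $\cC$ in which the generator acts by $\rho$.
\end{proposition}

\begin{proof}
Let $E'$ be the Morava $E$-theory of the Honda formal group over $\FF_p$, so that $E$ is an $\EE_\infty$-$E'$-algebra. By base change it suffices to construct an $E'$-linear action on $\cC'=\cS\otimes\Perf(E')$. Let $\Aut$ be the grouplike $\EE_1$-space of $E'$-linear automorphisms of $\cC'$. Since $\pi_2E'$ contains a unit, $\rho^\ell\simeq\Sigma^2\simeq\id$ as $E'$-linear functors. So $\rho$ defines a homomorphism $G\rightarrow\pi_0\Aut$. The obstructions to lifting it to a map $\mathrm{B}G\rightarrow\mathrm{B}\Aut$ lie in the groups $\mathrm{H}^{j+2}(G;\pi_j\Aut)$ for $j\geq 1$.

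The spectrum of $E'$-linear endomorphisms of $\id_{\cC'}$ is the end of the mapping spectra between the representable diagrams. This is the limit of the constant diagram $E'$ over the twisted arrow category of $[\ell-2]$, which is weakly contractible. Hence it is $E'$. It follows that $\pi_1\Aut\cong(\pi_0E')^\times$ and that $\pi_j\Aut\cong\pi_{j-1}E'$ for $j\geq 2$. The first group is the product of $\FF_p^\times$ with a pro-$p$ group, and the others are $\ZZ_p$-modules. All are uniquely $\ell$-divisible because $\ell$ does not divide $p(p-1)$. So the obstruction groups vanish.
\end{proof}

\section{A finite algebra with no $K$-theory}\label{sec:phantom}

Let $G$ act diagonally on $\cD=\Perf(\cX)\otimes_e\cC$, and define the $E$-linear category
\[
\cP_\ell=\cD_G.
\]

\begin{theorem}\label{thm:annihilated}
The category $\cP_\ell$ is annihilated by a power of $\ell$.
\end{theorem}

\begin{proof}
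The generator of $G$ acts on $\cD$ by $\sigma\otimes\rho$, so $[\ind]\circ[\sigma\otimes\rho]=[\ind]$. By Proposition~\ref{prop:translation}(1), $\ell[\sigma\otimes\rho]=\ell[\id\otimes\rho]$. Hence $\ell[\ind]\circ[\id\otimes\rho]=\ell[\ind]$, and by induction
\[
\ell[\ind]\circ[\id\otimes\rho^i]=\ell[\ind]
\]
for every $i\geq 0$. Summing over $0\leq i<\ell$ and using Lemma~\ref{lem:rotation}, we get
\begin{equation}\label{eq:ind}
\ell^2[\ind]=0.
\end{equation}

The category $\cD$ is $G$-equivariantly a module over $\Perf(\cX)$. So $\cP_\ell$ is a module over $\Perf(\cX)^{hG}\simeq\Perf(\cY)$, and there is a ring map
\[
\KK_0(\cY)\rightarrow\KK_0(\Fun_E(\cP_\ell,\cP_\ell)).
\]
By the projection formula, $\ind\circ\res$ is the tensor product with $f_*\cO_\cX$. Thus $r=[f_*\cO_\cX]$ maps to $[\ind]\circ[\res]$. By Proposition~\ref{prop:translation}(2), $(r-\ell)^c=0$ for some $c\geq 1$. Expanding, $\ell^c=rr'$ for some $r'\in\KK_0(\cY)$. Therefore
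\[
\ell^c[\id_{\cP_\ell}]=[\ind]\circ[\res]\circ r',
\]
and~\eqref{eq:ind} shows that $\ell^{c+2}[\id_{\cP_\ell}]=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:phantom}]
Let $P\in\cC$ be the sum of the representable diagrams. It is a generator, and $\End(P)$ is a nonzero finite free $E$-module. The object $D=V\otimes P$ generates $\cD$, so $\cP_\ell\simeq\Perf(A_\ell)$ for $A_\ell=\End(\ind D)$. As an $E$-module,
\[
A_\ell\simeq\bigoplus_{i=0}^{\ell-1}\Map(V,\sigma^iV)\otimes_e\Map(P,\rho^iP).
\]
By Lemma~\ref{lem:generator} this is perfect, and the term with $i=0$ has $E$ as a summand.

Let $A=A_\ell\otimes_EA_{\ell'}$. It satisfies (1). For any $B$, the category $\Perf(A\otimes_EB)\simeq\cP_\ell\otimes_E\cP_{\ell'}\otimes_E\Perf(B)$ is annihilated by a power of $\ell$ and by a power of $\ell'$, by Theorem~\ref{thm:annihilated} and Lemma~\ref{lem:annihilated}. It is therefore annihilated by $1$, which gives (2).
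\end{proof}

\section{A regular model}\label{sec:model}

Let $\overline E$ be the quotient of $E$ by the sequence $(p,u_1,\ldots,u_{n-1})$, with any $\EE_1$-$E$-algebra structure; these exist by~\cite{angeltveit}. Then $\pi_*\overline E\cong\kappa[u^{\pm 1}]$. Write $\overline e=\tau_{\geq 0}\overline E$. The group $G$ acts on
\[
\overline\cC=\cC\otimes_E\Perf(\overline E)\simeq\Fun([\ell-2],\Perf(\overline E)).
\]

\begin{lemma}\label{lem:intervals}
Every object of $\overline\cC$ is a finite sum of indecomposable objects. The set $S$ of equivalence classes of indecomposables has $\ell(\ell-1)$ elements, each with $\pi_0\End\cong\kappa$, and $G$ acts freely on $S$.
\end{lemma}

\begin{proof}
The homotopy category of $\Perf(\overline E)$ is the category of finite-dimensional $\ZZ/2$-graded $\kappa$-vector spaces. An object of $\overline\cC$ is a chain of composable maps, so it is determined up to equivalence by its image in that homotopy category. By linear algebra it is a finite sum of interval objects. Such an object is constant, with value $\overline E$ or $\Sigma\overline E$, on a nonempty interval of $[\ell-2]$, and it is zero elsewhere. There are $\ell(\ell-1)$ of these, and each has endomorphism ring $\overline E$.

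Each interval object has a nonzero class in $\KK_0(\overline\cC)\cong\ZZ^{\ell-1}$. By Lemma~\ref{lem:rotation}, a class fixed by $\rho$ is killed by $\ell$, and so is zero. Thus $\rho$ fixes no element of $S$. As $\ell$ is prime, the action is free.
\end{proof}

Take the sum of one indecomposable from each orbit, and let $T\in\overline\cC^{hG}$ be the object induced from it. The underlying object of $T$ contains each element of $S$ exactly once. In particular it generates $\overline\cC$. Define
\[
\Lambda=\tau_{\geq 0}\End_{\overline\cC}(T).
\]
This is an $\EE_1$-$e$-algebra with $G$-action, and $\Perf(\Lambda[u^{-1}])\simeq\overline\cC$ equivariantly. The interval objects are obtained by base change from $\cC$. Hence $\End(T)$ is a finite sum of copies of $\overline E$ and $\Sigma\overline E$ as an $E$-module, and $\Lambda$ is a finite sum of copies of $\overline e$ and $\Sigma\overline e$ as an $e$-module. The ring $\pi_0\Lambda$ is a finite-dimensional $\kappa$-algebra. Its quotient by the radical is the product $\kappa^S$, on which $G$ acts by permuting the factors.

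\begin{lemma}\label{lem:auslander}
The $\Lambda$-module $\kappa^S$ is perfect.
\end{lemma}

\begin{proof}
For $M\in\overline\cC$, put $h(M)=\tau_{\geq 0}\Map(T,M)$. Every $M$ is a summand of a finite sum of copies of $T$, so $h(M)$ is a finitely generated projective $\Lambda$-module. Choose a map $M_1\rightarrow T$ such that the image of $\pi_0h(M_1)\rightarrow\pi_0\Lambda$ is the radical, and let $M_2$ be its fiber. The fiber $N$ of $h(M_1)\rightarrow h(T)$ is perfect, and it sits in a fiber sequence $h(M_2)\rightarrow N\rightarrow\Sigma^{-1}\kappa^S$.
\end{proof}

The bundle $V$ is pulled back from $\cY$, so $G$ acts on $\End(V)$. We can now define the ring of Theorem~\ref{thm:main}:
\[
R=(\End(V)\otimes_e\Lambda)\rtimes G.
\]
Consider the $\Perf(\cY)$-modules
\[
\cR=(\Perf(\cX)\otimes_e\Perf(\Lambda))_G\qquad\text{and}\qquad\overline\cR=(\Perf(\cX)\otimes_e\Perf(\kappa^S))_G.
\]
Since $V$ is an equivariant generator, $\cR\simeq\Perf(R)$. Since $G$ acts freely on $S$, with $\ell-1$ orbits, $\overline\cR\simeq\Perf(X_\kappa)^{\times(\ell-1)}$. Extension of scalars along $\Lambda\rightarrow\kappa^S$ gives a $\Perf(\cY)$-linear functor $\cR\rightarrow\overline\cR$. By Lemma~\ref{lem:auslander}, restriction of scalars gives a $\Perf(\cY)$-linear functor $\overline\cR\rightarrow\cR$.

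Let $U$ be one of $U_0$, $U_1$, and $U_0\cap U_1$, and let $O_U$ be the ring of functions on $f^{-1}U$. Then $\cR(U)\simeq\Perf(B_U)$ and $\overline\cR(U)\simeq\Perf(\overline B_U)$, where
\[
B_U=(O_U\otimes_e\Lambda)\rtimes G\qquad\text{and}\qquad\overline B_U=(O_U\otimes_e\kappa^S)\rtimes G.
\]

\begin{lemma}\label{lem:local}
The ring $B_U$, its element $u$, and the quotient $\overline B_U$ of $\pi_0B_U$ satisfy the hypotheses of Proposition~\ref{prop:devissage}.
\end{lemma}

\begin{proof}
The ring $O_U$ is flat over $e$, and $O_U\otimes_e\kappa$ is the coordinate ring $C$ of an affine open subset of $X_\kappa$. So $B_U$ is connective, with $\pi_iB_U\cong(C\otimes_\kappa\pi_i\Lambda)\rtimes G$. This gives the finiteness hypotheses, and it shows that $\overline B_U$ is the quotient of $\pi_0B_U$ by a nilpotent ideal. The element $u$ is central, and $B_U/u$ is concentrated in degrees $0$ and $1$. The ring $\overline B_U$ is Morita equivalent to a product of $\ell-1$ copies of the regular ring $C$. Finally, $\overline B_U\simeq\kappa^S\otimes_\Lambda B_U$ as a $B_U$-module, and this is perfect by Lemma~\ref{lem:auslander}.
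\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sequence}]
The composite $\overline\cR\rightarrow\cR\rightarrow\cR\otimes_e\Perf(E)$ is zero. By Lemma~\ref{lem:local} and Proposition~\ref{prop:devissage}, the resulting sequence of $K$-theory spectra is a fiber sequence over each of $U_0$, $U_1$, and $U_0\cap U_1$. By~\eqref{eq:mv} it is a fiber sequence over $\cY$. This is the sequence in the statement. For its third term, note that
\[
\Perf(R[u^{-1}])\simeq(\Perf(\cX)\otimes_e\overline\cC)_G\simeq\cP_\ell\otimes_E\Perf(\overline E),
\]
and apply Theorem~\ref{thm:annihilated} and Lemma~\ref{lem:annihilated}.
\end{proof}

\section{Rognes' problem}\label{sec:rognes}

Write $\KK^{\mathrm{inv}}$ for the $p$-completed fiber of the cyclotomic trace $\KK\rightarrow\TC$. It is a localizing invariant. By the Dundas--Goodwillie--McCarthy theorem~\cite{dgm}, it inverts maps of connective $\EE_1$-rings which are surjective on $\pi_0$ with nilpotent kernel.

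\begin{proof}[Proof of Theorem~\ref{thm:main}]
As a spectrum, $R$ is a sum of $\ell$ copies of $\End(V)\otimes_e\Lambda$, and hence a finite sum of shifts of $\End(V)\otimes_e\overline e$. By Lemma~\ref{lem:generator}, the latter is the fiber of a map of finite free $\overline e$-modules, and it is nonzero. That map is a matrix over the field $\pi_0\overline e=\kappa$. So its fiber is a sum of copies of $\overline e$ and $\Sigma^{-1}\overline e$. The field spectrum $\overline E$ is a finite sum of shifts of $K(n)$ by~\cite[Section~1]{hs}, so $\overline e$ is a finite sum of shifts of $k(n)$. If $F$ is a generalized Moore spectrum of type $n$, then $k(n)_*F$ is free of finite rank over $\FF_p[v_n]$. This proves (1).

By Theorem~\ref{thm:sequence},
\begin{equation}\label{eq:plocal}
\KK(R)_{(p)}\simeq\KK(X_\kappa)_{(p)}^{\oplus(\ell-1)}.
\end{equation}
The negative $K$-groups of a regular scheme vanish. The positive $K$-groups of a smooth projective curve over $\kappa$ are finite of order prime to $p$, by the theorem of Harder and Quillen~\cite[Theorem~VI.6.1]{weibel}. This proves (2).

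The maps $B_U\rightarrow\overline B_U$ induce equivalences on $\KK^{\mathrm{inv}}$. By~\eqref{eq:mv}, it follows that $\KK^{\mathrm{inv}}(R)\simeq\KK^{\mathrm{inv}}(X_\kappa)^{\oplus(\ell-1)}$. Now $\KK(X_\kappa)/p$ has finite total homotopy, by the above and because $\KK_0(X_\kappa)$ is finitely generated. So does $\TC(X_\kappa)/p$, since $\TC$ of a smooth proper category over a finite field is a perfect $\ZZ_p$-module~\cite{amn}. Hence $\KK^{\mathrm{inv}}(R)/p$ has finite total homotopy. So does $\KK(R)/p$ by~\eqref{eq:plocal}, and therefore so does $\TC(R)/p$. Being $p$-complete, $\TC(R)$ is then bounded below and of fp-type at most $0$.

To see that the fp-type is exactly $0$, compose $\cR\rightarrow\overline\cR$ with restriction to a rational point of one copy of $X_\kappa$. This sends $R$ to a nonzero vector space in degree zero. So the image of $[R]$ in $\TC_0(R)$ maps to a positive integer in $\TC_0(\kappa)\cong\ZZ_p$, and $\TC_0(R)$ is infinite.
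\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:connective}]
The connective cover of a shift of $k(n)$ is again a shift of $k(n)$, which gives the first assertion. The fiber of $\tau_{\geq 0}R\rightarrow R$ is bounded and $p$-torsion, so it is $T(m)$-acyclic for all $m\geq 0$.

The purity theorem~\cite{lmmt} says that for $m\geq 1$, a map of $\EE_1$-rings which is a $T(m-1)$-equivalence and a $T(m)$-equivalence induces a $T(m)$-equivalence on $K$-theory. By Theorem~\ref{thm:main}(2), $\KK(R)$ is $T(m)$-acyclic for $m\geq 1$. Hence so is $\KK(\tau_{\geq 0}R)$.

The quotient of the finite $\FF_p$-algebra $\pi_0R$ by its radical is a product of matrix algebras over finite fields. So $\KK^{\mathrm{inv}}(\tau_{\geq 0}R)$ is a finite sum of spectra $\KK^{\mathrm{inv}}(\FF_q)\simeq\Sigma^{-2}\mathrm{H}\ZZ_p$. It is $T(m)$-acyclic for $m\geq 1$, and the assertion for $\TC$ follows.
\end{proof}

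\begin{remark}
For $1\leq h\leq n+1$, let $\BP{h-1}$ be one of the forms studied in~\cite{hw}. The product $R\times\BP{h-1}_p$ has fp-type $n$, and its topological cyclic homology has fp-type $h$. So, if purity of the fp-type is not required, every value from $0$ to $n+1$ occurs.
\end{remark}

The presence of odd homotopy groups in our examples is not an accident.

\begin{proposition}
Let $B$ be an $\EE_1$-$E$-algebra which is perfect as an $E$-module. If the $\pi_0E$-modules $\pi_0B$ and $\pi_1B$ have different ranks, then $\KK(B)$ is not $T(n+1)$-acyclic.
\end{proposition}

\begin{proof}
Extension followed by restriction of scalars, $\KK(E)\rightarrow\KK(B)\rightarrow\KK(E)$, is multiplication by $[B]\in\KK_0(E)$. Since $\pi_0E$ is a regular local ring, a finite free resolution of $\pi_*B$ shows that $[B]$ is the difference of the two ranks. This is a nonzero integer. The $\EE_\infty$-ring $L_{T(n+1)}\KK(E)$ is nonzero by~\cite{yuan}. It is then not $K(n+1)$-acyclic~\cite{lmmt}, so it is rationally nonzero by~\cite{mnn}. Thus the composite is nonzero after $T(n+1)$-localization.
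\end{proof}

The ring $R$ has a negative homotopy group, which comes from $\mathrm{H}^1(X,\cO_X)$. Passing to the connective cover preserves the failure of redshift, but we lose control of the fp-type of $\TC$. We do not know whether both can be had at once.

\begin{question}
Is there a connective $\EE_1$-ring of fp-type $n\geq 1$ whose topological cyclic homology has fp-type at most $n$?
\end{question}

\begin{thebibliography}{99}\small

\bibitem{ak} G.~Angelini-Knoll, \emph{Syntomic cohomology of truncated Brown--Peterson spectra}, arXiv:2602.14380.

\bibitem{akhw} G.~Angelini-Knoll, J.~Hahn, and D.~Wilson, \emph{Syntomic cohomology of Morava $K$-theory}, arXiv:2410.07048.

\bibitem{angeltveit} V.~Angeltveit, \emph{Topological Hochschild homology and cohomology of $A_\infty$ ring spectra}, Geom. Topol. \textbf{12} (2008), 987--1032.

\bibitem{abg} B.~Antieau, T.~Barthel, and D.~Gepner, \emph{On localization sequences in the algebraic $K$-theory of ring spectra}, J. Eur. Math. Soc. \textbf{20} (2018), 459--487.

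\bibitem{agh} B.~Antieau, D.~Gepner, and J.~Heller, \emph{$K$-theoretic obstructions to bounded $t$-structures}, Invent. Math. \textbf{216} (2019), 241--300.

\bibitem{amn} B.~Antieau, A.~Mathew, and T.~Nikolaus, \emph{On the Blumberg--Mandell K\"unneth theorem for TP}, Selecta Math. \textbf{24} (2018), 4555--4576.

\bibitem{auslander} M.~Auslander, \emph{Representation dimension of Artin algebras}, Queen Mary College Mathematics Notes, 1971.

\bibitem{ar02} C.~Ausoni and J.~Rognes, \emph{Algebraic $K$-theory of topological $K$-theory}, Acta Math. \textbf{188} (2002), 1--39.

\bibitem{ar08} C.~Ausoni and J.~Rognes, \emph{The chromatic red-shift in algebraic $K$-theory}, in Guido's book of conjectures, Enseign. Math. \textbf{54} (2008).

\bibitem{ar12} C.~Ausoni and J.~Rognes, \emph{Algebraic $K$-theory of the first Morava $K$-theory}, J. Eur. Math. Soc. \textbf{14} (2012), 1041--1079.

\bibitem{barwick} C.~Barwick, \emph{On exact $\infty$-categories and the theorem of the heart}, Compos. Math. \textbf{151} (2015), 2160--2186.

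\bibitem{bl} C.~Barwick and T.~Lawson, \emph{Regularity of structured ring spectra and localization in $K$-theory}, arXiv:1402.6038.

\bibitem{bgt} A.~J. Blumberg, D.~Gepner, and G.~Tabuada, \emph{A universal characterization of higher algebraic $K$-theory}, Geom. Topol. \textbf{17} (2013), 733--838.

\bibitem{bm} A.~J. Blumberg and M.~A. Mandell, \emph{The localization sequence for the algebraic $K$-theory of topological $K$-theory}, Acta Math. \textbf{200} (2008), 155--179.

\bibitem{bgs} C.~B\"ohning, H.-C. Graf von Bothmer, and P.~Sosna, \emph{On the derived category of the classical Godeaux surface}, Adv. Math. \textbf{243} (2013), 203--231.

\bibitem{bsy} R.~Burklund, T.~M. Schlank, and A.~Yuan, \emph{The chromatic Nullstellensatz}, arXiv:2207.09929.

\bibitem{cmnn20} D.~Clausen, A.~Mathew, N.~Naumann, and J.~Noel, \emph{Descent in algebraic $K$-theory and a conjecture of Ausoni--Rognes}, J. Eur. Math. Soc. \textbf{22} (2020), 1149--1200.

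\bibitem{cmnn24} D.~Clausen, A.~Mathew, N.~Naumann, and J.~Noel, \emph{Descent and vanishing in chromatic algebraic $K$-theory via group actions on ring spectra}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{57} (2024); arXiv:2011.08233.

\bibitem{dgm} B.~I. Dundas, T.~G. Goodwillie, and R.~McCarthy, \emph{The local structure of algebraic $K$-theory}, Springer, 2013.

\bibitem{dk} T.~Dyckerhoff and M.~Kapranov, \emph{Triangulated surfaces in triangulated categories}, J. Eur. Math. Soc. \textbf{20} (2018), 1473--1524.

\bibitem{go} S.~Gorchinskiy and D.~Orlov, \emph{Geometric phantom categories}, Publ. Math. IH\'ES \textbf{117} (2013), 329--349.

\bibitem{gs} M.~Groth and J.~\v{S}\v{t}ov\'{\i}\v{c}ek, \emph{Abstract representation theory of Dynkin quivers of type $A$}, Adv. Math. \textbf{293} (2016), 856--941.

\bibitem{hw} J.~Hahn and D.~Wilson, \emph{Redshift and multiplication for truncated Brown--Peterson spectra}, Ann. of Math. \textbf{196} (2022), 1277--1351.

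\bibitem{hs} M.~J. Hopkins and J.~H. Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. \textbf{148} (1998), 1--49.

\bibitem{katz} N.~Katz, \emph{Serre--Tate local moduli}, in Surfaces alg\'ebriques, Lecture Notes in Math. \textbf{868}, Springer, 1981, 138--202.

\bibitem{krah} J.~Krah, \emph{A phantom on a rational surface}, Invent. Math. \textbf{235} (2024), 1009--1018.

\bibitem{lmmt} M.~Land, A.~Mathew, L.~Meier, and G.~Tamme, \emph{Purity in chromatically localized algebraic $K$-theory}, J. Amer. Math. Soc. \textbf{37} (2024), 1011--1040.

\bibitem{lt} M.~Land and G.~Tamme, \emph{On the $K$-theory of pullbacks}, Ann. of Math. \textbf{190} (2019), 877--930.

\bibitem{ell} J.~Lurie, \emph{Elliptic cohomology I: spectral abelian varieties}, available from the author's webpage.

\bibitem{rotation} J.~Lurie, \emph{Rotation invariance in algebraic $K$-theory}, available from the author's webpage.

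\bibitem{sag} J.~Lurie, \emph{Spectral algebraic geometry}, available from the author's webpage.

\bibitem{mr} M.~Mahowald and C.~Rezk, \emph{Brown--Comenetz duality and the Adams spectral sequence}, Amer. J. Math. \textbf{121} (1999), 1153--1177.

\bibitem{mnn} A.~Mathew, N.~Naumann, and J.~Noel, \emph{On a nilpotence conjecture of J.~P. May}, J. Topol. \textbf{8} (2015), 917--932.

\bibitem{quillen} D.~Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes in Math. \textbf{341}, Springer, 1973, 85--147.

\bibitem{ramzi} M.~Ramzi, \emph{Chromatic noshift}, arXiv:2604.01863.

\bibitem{rognes} J.~Rognes, \emph{Algebraic $K$-theory of finitely presented ring spectra}, Oberwolfach abstract, September 2000.

\bibitem{weibel} C.~A. Weibel, \emph{The $K$-book}, Graduate Studies in Mathematics \textbf{145}, Amer. Math. Soc., 2013.

\bibitem{yuan} A.~Yuan, \emph{Examples of chromatic redshift in algebraic $K$-theory}, J. Eur. Math. Soc. \textbf{28} (2026), 3453--3473.

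\end{thebibliography}
\end{document}
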